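\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Gnp}{G(n,p)}
\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\Sym}{\mathfrak S}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\setlist{itemsep=0.1em,topsep=0.2em}

\title{Transference for bounded degree spanning trees in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  By a theorem of Koml\'os, S\'ark\"ozy, and Szemer\'edi, minimum degree
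  slightly above $n/2$ forces every spanning tree of bounded degree. We
  transfer this theorem to random graphs at the optimal density: for
  $p\ge C\log n/n$, with high probability every spanning subgraph of $\Gnp$ with
  minimum degree at least $(1/2+\gamma)np$ contains all such trees. This was
  previously known for $p\ge C(\log n/n)^{1/3}$. The proof uses the absorbing
  method, with prescribed vertices handled by expansion and contraction. Its
  main ingredient is a spanning linkage by paths of length
  $O(\log n/\log\log n)$, obtained from partial routings by Fourier analysis on
  the symmetric group.
\end{abstract}

\section{Introduction}

Dirac's theorem shows that an $n$-vertex graph with minimum degree at least
$n/2$ has a spanning path. Koml\'os, S\'ark\"ozy, and Szemer\'edi~\cite{KSS}
proved that little more is needed for other trees: for fixed $\Delta$ and
$\gamma>0$ and large $n$, minimum degree $(1/2+\gamma)n$ forces every
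$n$-vertex tree of maximum degree at most $\Delta$. In the binomial random
graph $\Gnp$ the corresponding problem was for a long time a conjecture of Kahn.
It was settled by Montgomery~\cite{Mon}, who showed that for $p\ge C\log n/n$
the random graph contains all these trees with high probability\footnote{That
is, with probability tending to one as $n\to\infty$; we write w.h.p.\ for
short.}. Recently Cohen Antonir, Lichev, and Zhukovskii~\cite{CLZ} showed that
$C$ can be taken independent of $\Delta$.

The two settings meet in the notion of \emph{local resilience}, introduced by
Sudakov and Vu~\cite{SV}. Here an adversary inspects $\Gnp$ and deletes edges,
subject only to a minimum degree condition. Lee and Sudakov~\cite{LS} proved
that for $p\gg\log n/n$, w.h.p.\ every subgraph of minimum degree
$(1/2+o(1))np$ is Hamiltonian. Many results of this type have followed;
see~\cite{ABKN} for a recent account.

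For trees the picture has been less complete. Balogh, Csaba, and
Samotij~\cite{BCS} obtained the optimal result for \emph{almost} spanning trees,
which leave a small constant fraction of the vertices uncovered. For spanning
trees, the best bound we know of is due to Allen, B\"ottcher, Ehrenm\"uller, and
Taraz~\cite{ABET} and requires $p\ge C(\log n/n)^{1/3}$. The optimal density is
known if the order of play is reversed, so that a dense graph is fixed first and
then sparsified at random~\cite{PSSS}. In that model, however, the adversary
cannot react to the random edges.

Our main result closes this gap.

\begin{theorem}\label{thm:main}
  For every $\Delta\ge2$ and $\gamma>0$ there is a $C>0$ such that, if
  $p\ge C\log n/n$, then w.h.p.\ every spanning subgraph $G\subseteq\Gnp$ with
  $\delta(G)\ge(1/2+\gamma)np$ contains every $n$-vertex tree of maximum degree
  at most $\Delta$.
\end{theorem}

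The constant $1/2$ cannot be lowered, since deleting the edges across a typical
bisection disconnects the graph and roughly halves all degrees. The density is
optimal up to the value of $C$, because for $p\le\log n/(2n)$ the random graph
itself w.h.p.\ has isolated vertices. Theorem~\ref{thm:main} contains
Montgomery's theorem, which our proof does not use. Our constant $C$ does depend
on $\Delta$, and we do not know whether this dependence can be removed as
in~\cite{CLZ}.

The same argument applies to unions of long cycles. For the random graph itself
such a result is proved in~\cite{CLZ}.

\begin{theorem}\label{thm:cycles}
  For every $\gamma>0$ there are $C,C'>0$ such that, if $p\ge C\log n/n$, then
  w.h.p.\ every spanning subgraph $G\subseteq\Gnp$ with
  $\delta(G)\ge(1/2+\gamma)np$ contains every $2$-regular $n$-vertex graph whose
  cycles all have length at least $C'\log n/\log\log n$.
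\end{theorem}

The bound on the lengths has the right order: for $p=C\log n/n$ there are w.h.p.\
only $n^{1/2+o(1)}$ cycles shorter than $\log n/(2\log\log n)$.

Our treatment of prescribed vertices resembles an idea from the work of Petrova and Truji\'c~\cite{PT} on
loose Hamilton cycles, which builds on the contraction method of Ferber and
Kwan~\cite{FK}. In an adversarial subgraph one only controls the edges between
large sets, and the neighbourhood of a prescribed vertex is too small for that.
Petrova and Truji\'c therefore first expand the vertex into a large family of
rooted configurations, contract each of them to a point, and argue about the
resulting large set. They need two hops. At our density the number of hops is
unbounded, and we keep the configurations disjoint by the method of Friedman and
Pippenger~\cite{FP}. We use expansion of this kind to steer trees into dense
subgraphs (Section~\ref{sec:fill}) and to join prescribed vertices
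(Section~\ref{sec:connect}).

As in Krivelevich~\cite{Kri} and Montgomery~\cite{Mon}, the last vertices are
absorbed either by leaves or by long bare paths (Section~\ref{sec:absorb}). For
bare paths one has to link prescribed pairs by paths which together cover a given
set exactly. Hyde, Morrison, M\"uyesser, and Pavez-Sign\'e~\cite{HMMP} did this
in pseudorandom graphs with sorting networks, but the resulting paths are too
long for us. Linking systems of optimal length are found in~\cite{CLZ}, in the
random graph itself. Our main new step works in any subgraph as in
Theorem~\ref{thm:main}. We build networks that route five sixths of the paths at
will, while the remaining sixth collects all unused vertices and is permuted in
a way we do not control. We then show that $72$ such networks and one parity
switch realise every permutation. The theorems are deduced in
Section~\ref{sec:proof}.

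\section{Preliminaries}

We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$, and
$N(v)$ for the neighbourhood of a vertex. For not necessarily disjoint sets $X$
and $Y$, $e_G(X,Y)$ counts the pairs $(x,y)\in X\times Y$ with $xy\in E(G)$. The
length of a path is its number of edges, and a path is \emph{bare} if its
interior vertices have degree two. The symmetric group on $[N]=\{1,\dots,N\}$ is
$\Sym_N$. Logarithms are natural. We use Chernoff's inequality and the Lov\'asz
local lemma in their standard forms~\cite{AS}.

Until the very end of Section~\ref{sec:proof} we fix $\Delta\ge2$ and
$0<\gamma<1/10$. We choose an integer $K$ large in terms of $\Delta$ and
$\gamma$, then $C$ large in terms of $K$, and let $n$ be sufficiently large. Put
\[
  \eps:=\frac{\gamma}{10},\qquad p:=\frac{C\log n}{n},\qquad
  m:=\Big\lceil\frac{30\log\log n}{\eps^2p}\Big\rceil,\qquad
  g:=\frac{\log n}{\log\log n}.
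\]
All trees and forests have maximum degree at most $\Delta$.

\subsection{Distribution of edges}

The next lemma is the only place where we use the randomness of the host graph.

\begin{lemma}\label{lem:edges}
  W.h.p.\ $\Gamma\sim\Gnp$ has maximum degree at most $2np$ and satisfies:
  \begin{enumerate}[(i)]
    \item $e_\Gamma(X,Y)\le(1+\eps)p|X||Y|$ whenever $|X|,|Y|\ge m$;
    \item $e(\Gamma[S])\le|S|\max\{4p|S|,\,2\log\log n\}$ for every set $S$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The degree bound follows from Chernoff's inequality. For (i), fix sizes
  $x\ge y\ge m$. There are at most $(en/x)^{2x}\le e^{3x\log\log n}$ pairs of
  sets of these sizes. For each pair, $e_\Gamma(X,Y)$ is a sum of independent
  variables in $[0,2]$ with mean at most $pxy$. So the bound fails with
  probability at most $e^{-\eps^2pxy/6}\le e^{-5x\log\log n}$, and the union
  bound applies.

  For (ii), let $\lambda:=\max\{4ps,2\log\log n\}$. The probability that some
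  $s$-set spans more than $\lambda s$ edges is at most
  \[
    \Big[\frac{en}{s}\Big(\frac{esp}{2\lambda}\Big)^{\lambda}\Big]^s
    \le\Big[\frac{e^2np}{2\lambda}\Big(\frac e8\Big)^{\lambda-1}\Big]^s
    \le\big[e^3np\,e^{-\lambda}\big]^s\le\Big[\frac{e^3C}{\log n}\Big]^s.
  \]
  The sum over $s\ge1$ is $o(1)$.
\end{proof}

From now on $\Gamma$ is a fixed graph on an $n$-set $V$ with these properties,
and $G\subseteq\Gamma$ is a fixed spanning subgraph with
\begin{equation}\label{eq:mindeg}
  \delta(G)\ge(1/2+2\gamma)np.
\end{equation}
Neighbours, paths, and embeddings always refer to $G$.

\subsection{Expansion}

\begin{lemma}\label{lem:expand}
  Suppose that every vertex of a non-empty set $X$ has at least $\theta$
  neighbours in a set $Y$.
  \begin{enumerate}[(i)]
    \item If $|X|\ge m$ and $\theta\ge2pm$, then $|Y|\ge\theta/((1+\eps)p)$.
    \item If $|X|\le2m$ and $\theta\ge70d^2pm$ for some $d\ge1$, then
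      $|Y|>d|X|$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  In (i), Lemma~\ref{lem:edges}(i) gives
  $\theta|X|\le(1+\eps)p|X|\max\{|Y|,m\}$, and the maximum cannot be $m$. If (ii)
  fails, then $|X\cup Y|\le2d|X|\le4dm$. Lemma~\ref{lem:edges}(ii) then gives
  $\theta|X|/2\le2d|X|\cdot16dpm$, a contradiction.
\end{proof}

We grow trees by letting vertices request neighbours one at a time. The next
lemma is the argument of Friedman and Pippenger~\cite{FP}, in the form given to
it by Haxell~\cite{Hax}. The possibility of undoing steps goes back
to~\cite{FFP}; see also~\cite{Mon,DKN}.

\begin{definition}
  A \emph{$(d,\theta)$-system}, where $d\in\mathbb N$ and $\theta\ge70d^2pm$,
  consists of a set $R\subseteq V$ and sets $O(v)\subseteq N(v)$ of size at least
  $\theta$, for $v\in R$. Write $O(X):=\bigcup_{v\in X}O(v)$. An
  \emph{assignment} is a map $f$ from a subset of $V$ to $R$ such that
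  $w\in O(f(w))$ for all $w\in\dom f$; we say that $f(w)$ \emph{owns} $w$. It is
  \emph{safe} if
  \[
    s_f(X):=|O(X)\setminus\dom f|-d|X|+|f^{-1}(X)|\ge0
    \qquad\text{for all $X\subseteq R$ with $|X|\le2m$.}
  \]
\end{definition}

\begin{lemma}\label{lem:safe}
  In a $(d,\theta)$-system the following hold.
  \begin{enumerate}[(i)]
    \item The empty assignment is safe, and so is every restriction of a safe
      assignment.
    \item If $f$ is safe, $|\dom f|<\theta/(4p)$, and $v\in R$ owns fewer than
      $d$ vertices, then there is a $w\in O(v)\setminus\dom f$ such that giving
      $w$ to $v$ yields a safe assignment.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The empty assignment is safe by Lemma~\ref{lem:expand}(ii). Removing a vertex
  $w$ from $\dom f$ leaves $s_f(X)$ unchanged if $f(w)\in X$ and does not
  decrease it otherwise. This proves (i).

  For (ii), call $X$ \emph{tight} if $|X|\le2m$ and $s_f(X)=0$. If
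  $m\le|X|\le2m$, then Lemma~\ref{lem:expand}(i) gives
  $s_f(X)>\theta/(2p)-\theta/(4p)-2dm\ge0$. Hence tight sets have fewer than $m$
  elements. As $s_f$ is submodular, the union of two tight sets is tight. In
  particular, the union $Z$ of all tight sets avoiding $v$ is tight. From
  $s_f(Z\cup\{v\})\ge0$ we get
  \[
    |O(v)\setminus(O(Z)\cup\dom f)|\ge d-|f^{-1}(v)|>0.
  \]
  Give a vertex $w$ of this set to $v$. This does not change $s_f(X)$ if
  $v\in X$ or if $X$ is tight, and it lowers every other value by at most one.
\end{proof}

We call an application of (ii) a \emph{request} by $v$. Thus a
$(d,\theta)$-system serves any sequence of at most $\theta/(4p)$ requests with
distinct vertices, as long as no vertex makes more than $d$ of them. To embed a
vertex of a rooted tree \emph{by a request} means to place it on the vertex
granted to the image of its parent.

\subsection{Degree inheritance}

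We split $V$ into parts of size $\Theta(m)$ which inherit the degree condition.
These parts are too small for a union bound, so we use the local lemma, as
Hefetz, Krivelevich, and Szab\'o did in~\cite{HKS}.

\begin{lemma}\label{lem:atoms}
  There are an integer $a$ with $Km\le a\le2Km$ and disjoint $a$-sets, covering
  all but at most $\log n$ vertices, such that every vertex has at least
  $(1/2+\gamma)pa$ neighbours in each of them.
\end{lemma}
\begin{proof}
  Let $M:=\lfloor n/(Km)\rfloor\le\log n$ and $a:=\lfloor n/M\rfloor$. Fix $a$
  disjoint groups of $M$ vertices; they miss fewer than $M$ vertices. Distribute
  each group among sets $A_1,\dots,A_M$ by an independent uniformly random
  bijection. The number of neighbours of $v$ in $A_j$ is a sum of independent
  Bernoulli variables. By~\eqref{eq:mindeg} its mean is at least
  $(1/2+3\gamma/2)pa$. It is therefore too small with probability at most
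  $e^{-\gamma^2pa/8}\le\log^{-10}n$. This event is determined by the groups that
  meet $N(v)$, so it is independent of all but $(2npM)^2\le\log^5n$ of the other
  such events. The local lemma completes the proof.
\end{proof}

Fix such sets and call them \emph{atoms}. Note that $a=o(n)$ and
\begin{equation}\label{eq:ag}
  ag=O(n/C),
\end{equation}
where the implied constant does not depend on $C$. A \emph{pool} is a non-empty
union of atoms. If $Q$ is a pool with $|Q|\ge140d^2m$, then the sets
$O(v):=N(v)\cap Q$, for $v\in V$, form a $(d,p|Q|/2)$-system. We call it the
\emph{$d$-system of $Q$}. It serves $|Q|/8$ requests.

A non-empty set $U$ is \emph{full} if the atoms contained in $U$ cover all but
at most $\eps|U|$ of its vertices. The following lemma is what lets us use up
arbitrary leftover vertices.

\begin{lemma}\label{lem:matching}
  There is a perfect matching between any two disjoint full sets of equal size.
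\end{lemma}
\begin{proof}
  Let the sets have size $s$. Every vertex has at least
  $(1/2+\gamma)(1-\eps)ps\ge(1/2+\gamma/2)ps$ neighbours in each of them. By
  Lemma~\ref{lem:expand}, a subset $Z$ of one side has at least $|Z|$ neighbours
  on the other side if $|Z|<m$, and more than $s/2$ if $|Z|\ge m$. So Hall's
  condition holds on both sides for sets of size at most $\lceil s/2\rceil$,
  which is enough for a perfect matching.
\end{proof}

\subsection{Trees and permutations}

A \emph{branch} of a rooted tree consists of a vertex, its \emph{top}, and all
descendants of that vertex.

\begin{lemma}\label{lem:split}
  \begin{enumerate}[(i)]
    \item A rooted tree with at least $w\ge1$ marked vertices has a branch with
      between $w$ and $2\Delta w$ marked vertices.
    \item A tree with at least $s\ge1$ vertices can be partitioned into subtrees
      with between $s$ and $3\Delta s$ vertices.
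  \end{enumerate}
\end{lemma}
\begin{proof}
  For (i), take a smallest branch with at least $w$ marked vertices. For (ii),
  mark all vertices and cut off branches by (i) until fewer than $s$ vertices
  remain. Add these to an adjacent part.
\end{proof}

We also need a bound on the dimensions of the irreducible complex
representations of $\Sym_N$.

\begin{theorem}[Liebeck and Shalev~\cite{LiS}]\label{thm:zeta}
  As $N\to\infty$, we have $\sum_\rho(\dim\rho)^{-1}=2+o(1)$, where the sum is
  over the irreducible representations of $\Sym_N$.
\end{theorem}

The trivial and the sign representation contribute $2$, so all the others
together contribute $o(1)$.

\section{Filling a set with an almost spanning forest}\label{sec:fill}

In this section we embed forests while leaving only $O(m)$ vertices uncovered.
Put $b:=\lceil10^5\Delta/\gamma^3\rceil\,a$.

\begin{lemma}\label{lem:fill}
  Let $U$ be a full set and $F$ a forest with $v(F)\le|U|-10b$. Suppose that
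  each component of $F$ has at least $b$ vertices and a root $x$, for which a
  vertex $v_x\notin U$ is given. Then $F$ embeds into $U$ so that each root $x$
  is mapped to a neighbour of $v_x$.
\end{lemma}

The idea is to embed small subtrees between the current leftover and a fresh
pool. By the degree condition we can go on until slightly more than half of the
pool is used. If the larger colour class is always sent to the leftover, then
the leftover shrinks, even after the rest of the pool is added to it.

The difficulty is that each subtree has to start at a prescribed vertex, which
may be far from the dense subgraph we want to use. As in~\cite{PT}, we first
expand from this vertex.

\begin{lemma}\label{lem:enter}
  Let $H\subseteq G$ be bipartite with parts $Y_1,Y_2$ and minimum degree at
  least $\gamma pb/4$. Let $A,A'$ be distinct atoms disjoint from $V(H)$, and let
  $v\notin A\cup A'\cup V(H)$. Then every rooted tree $S$ with
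  $v(S)\le\gamma^2b/128$ embeds into $A\cup A'\cup V(H)$ so that its root is
  mapped to a neighbour of $v$ and at most $v(S)/2$ vertices are mapped to $Y_2$.
\end{lemma}
\begin{proof}
  Lemma~\ref{lem:edges}(ii) gives $v(H)\ge\gamma b/32\ge2m$, so one part of $H$
  has at least $m$ vertices. Applying Lemma~\ref{lem:expand}(i) twice shows that
  both have at least $\gamma b/8$.

  Regard $v$ as the parent of the root of $S$ and measure depth from $v$. Let
  $h:=\lceil\log n/(4\log\Delta)\rceil$. The vertices of depth at least $h+2$
  will be embedded into $H$. Choose $Y\in\{Y_1,Y_2\}$ so that, if depth $h+2$ is
  sent to $Y$, at most half of these vertices end up in $Y_2$.

  Let $Z$ be the set of vertices of $A'$ with at least $\gamma p|Y|/4$ neighbours
  in $Y$. Then $|Z|\ge a/2$, as otherwise Lemma~\ref{lem:edges}(i) would give
  \[
    (1/2+\gamma)pa|Y|\le e_G(Y,A')\le(1+\eps)pa|Y|/2+\gamma pa|Y|/4.
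  \]
  Let $B_0$ be the set of vertices with fewer than $\gamma pa/2$ neighbours in
  $Z$. Each of them has at least $(1/2+\gamma/2)pa$ neighbours in
  $A'\setminus Z$, so $|B_0|<m$ by Lemma~\ref{lem:expand}(i).

  Starting from $B_0$, repeatedly add a vertex with at least $pa/4$ neighbours in
  the current set, and call the final set $B_1$. By Lemma~\ref{lem:expand}(i) we
  cannot add $m$ vertices, so $|B_1|<2m$. For $j\ge1$ let $B_{j+1}$ consist of
  the vertices of $B_j$ with at least $pa/4$ neighbours in $B_j$.
  Lemma~\ref{lem:expand}(ii) gives $|B_{j+1}|\le|B_j|/\Delta^4$, and hence
  $B_{h+1}=\emptyset$. Define
  \[
    O(u):=\begin{cases}
      (N(u)\cap A)\setminus B_j&\text{if $u\in B_j\setminus B_{j+1}$ for some $j\ge1$,}\\
      (N(u)\cap A)\setminus B_1&\text{if $u\notin B_1$.}
    \end{cases}
  \]
  These sets form a $(\Delta,pa/4)$-system. Moreover, if $j\ge1$ and
  $u\notin B_{j+1}$, then $O(u)$ avoids $B_j$.

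  Embed the vertices of depth $1,\dots,h$ by requests in this system. Those of
  depth $h$ land outside $B_1$, and so outside $B_0$. Embed depth $h+1$ by
  requests in the $(\Delta,\gamma pa/2)$-system given by the sets $N(u)\cap Z$,
  $u\notin B_0$. So far there have been at most $\Delta^{h+2}=o(a)$ requests,
  which both systems can serve. Finally, the sets $N(u)\cap Y$ for $u\in Z$ and
  $N_H(u)$ for $u\in V(H)$ form a $(\Delta,\gamma^2pb/32)$-system. It serves
  $\gamma^2b/128$ requests, and we use it for the rest of $S$. The three systems
  grant vertices from the disjoint sets $A$, $A'$, and $V(H)$, so the result is
  an embedding.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fill}]
  Let $s:=\lfloor\gamma^2b/(400\Delta)\rfloor\ge16a/\gamma$. By
  Lemma~\ref{lem:split}(ii), split $F$ into subtrees, called parts, with between
  $s$ and $\gamma^2b/128$ vertices. We embed the parts from the roots downwards.
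  Thus the top vertex of each part has to be mapped next to a known vertex,
  which is either some $v_x$ or already in use.

  Between the steps below, the unused vertices of $U$ are divided into
  \emph{fresh} atoms, of total size $u$, and a leftover set $W$. Initially all
  atoms inside $U$ are fresh. We maintain
  \begin{equation}\label{eq:inv}
    |W|\le4b+\gamma u/8,
  \end{equation}
  which holds at the start because $U$ is full. Since $|W|+u\ge10b$ at all times,
  \eqref{eq:inv} implies $u\ge2b$. Each step uses at most $2b$ fresh vertices, so
  it can always be carried out.

  If $|W|<3b$, move a fresh pool of size $b$ to $W$. This
  preserves~\eqref{eq:inv}.

  If $|W|\ge3b$, take a fresh pool $R$ of size $b$. Embed parts one after another
  until $F$ is finished or at least $(1+\gamma/2)b$ vertices have been embedded
  in this step. We ensure that each part has at most half of its vertices in $R$.
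  Then, when a part is due, at most $(1/2+\gamma/4)b$ vertices of $R$ are used,
  and $W$ contains a set $W'$ of $b$ unused vertices. By
  Lemma~\ref{lem:edges}(i), the number of edges between $W'$ and the unused
  vertices of $R$ is at least
  \[
    (1/2+\gamma)pb^2-(1+\eps)(1/2+\gamma/4)pb^2\ge\gamma pb^2/2.
  \]
  These edges contain a subgraph $H$ of minimum degree at least $\gamma pb/4$.
  Embed the part by Lemma~\ref{lem:enter}, with $Y_2\subseteq R$ and two fresh
  atoms. At the end of the step, move the unused vertices of $R$ and of these
  atoms to $W$.

  The step embeds at most $2b/s$ parts, so the extra atoms have at most
  $4ab/s\le\gamma b/4$ vertices. Hence $u$ drops by at most $2b$. Unless $F$ is
  finished, $|W|$ drops by at least
  $(1+\gamma/2)b-b-\gamma b/4=\gamma b/4$, and~\eqref{eq:inv} is preserved. As
  $u$ decreases in every step, the process ends with $F$ embedded.
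\end{proof}

\section{Connecting Lemma}\label{sec:connect}

We now join prescribed pairs by paths whose length is comparable to the diameter
of $\Gamma$. Let $d_*:=\lfloor\log^{1/4}n\rfloor$, let $k_*$ be least with
$d_*^{k_*}\ge m$, and put
\[
  \ell:=2k_*+2=(8+o(1))g.
\]

\begin{lemma}[Connecting Lemma]\label{lem:connect}
  Let $Q$ be a pool with $|Q|\ge n/\log^{1/4}n$. Consider a list of at most
  $|Q|/(40\ell)$ pairs of distinct vertices outside $Q$, in which no vertex
  occurs more than twice. Then these pairs can be joined by internally disjoint
  paths of length $\ell$ with interiors in $Q$.
\end{lemma}

We prove a more flexible statement, which is needed again for leaves. We expand
two sets into $m$ rooted paths each, contract the paths to their tips, and join
two tips through a common neighbour. All other paths are then released.

\begin{lemma}\label{lem:fans}
  Let $d\ge2$ and $k\ge0$ be integers with $d^k\le dm$, and let $Q,Q'$ be
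  disjoint pools with $|Q|\ge600d^2m$. Let $f$ be a safe assignment in the
  $2d$-system of $Q$ such that $|\dom f|\le|Q|/10$ and every vertex owns at most
  $d$ vertices. Let $Q''\subseteq Q'$ with $|Q''|<\gamma|Q'|$, and let
  $X,Y\subseteq\dom f\cup(V\setminus(Q\cup Q'))$ be disjoint sets of size
  $\lceil m/d^k\rceil$. Then there is a path
  \[
    x_0x_1\dots x_k\,w\,y_k\dots y_1y_0
  \]
  with $x_0\in X$, $y_0\in Y$, $w\in Q'\setminus Q''$, and all other vertices in
  $Q\setminus\dom f$, such that giving $x_i$ to $x_{i-1}$ and $y_i$ to $y_{i-1}$,
  for all $i\in[k]$, extends $f$ to a safe assignment.
\end{lemma}
\begin{proof}
  Grow a complete $d$-ary tree of depth $k$ from every vertex of $X\cup Y$. This
  takes at most $4(m+d^k)\le8dm<|Q|/40$ requests, and no vertex comes to own more
  than $2d$ vertices. So Lemma~\ref{lem:safe}(ii) applies throughout. The trees
  on each side have at least $m$ vertices at depth $k$. By
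  Lemma~\ref{lem:expand}(i), each of these two sets has at least
  $(1/2+\gamma/2)|Q'|$ neighbours in $Q'$. Hence some $w\in Q'\setminus Q''$ has
  a neighbour in both. Keep $f$ and the two paths leading to these neighbours.
  The resulting assignment is safe by Lemma~\ref{lem:safe}(i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:connect}]
  Split $Q$ into pools $Q_1,Q_2$ of size at least $|Q|/3\ge600d_*^2m$. Treat the
  pairs in turn by Lemma~\ref{lem:fans}, with $d_*,k_*,Q_1,Q_2$ as $d,k,Q,Q'$,
  the two vertices of the pair as $X$ and $Y$, and the middle vertices of the
  earlier paths as $Q''$. Throughout, at most $|Q|/40\le|Q_1|/10$ vertices of
  $Q_1$ and $o(|Q_2|)$ vertices of $Q_2$ are used, and every vertex owns at most
  two vertices.
\end{proof}

\section{The absorbing method for trees}\label{sec:absorb}

We need two absorbing statements. The first prepares leaves for absorption: it
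places their neighbours exactly on a given pool, so that
Lemma~\ref{lem:matching} can later match this pool to any full set of the same
size.

\begin{lemma}[Absorbing with leaves]\label{lem:leaves}
  Let $P,Q,Q'$ be disjoint pools with $|Q|\ge600\Delta^{20}m$ and
  $\gamma|Q'|>|P|$. Let $S$ be a tree with $v(S)\le|Q|/10$, and let $\cL$ be a
  set of at least $\Delta^{22}|P|$ of its leaves. Then there are a set
  $\cL'\subseteq\cL$ of $|P|$ leaves with distinct neighbours and an embedding of
  $S-\cL'$ into $P\cup Q\cup Q'$ which maps these neighbours onto $P$.
\end{lemma}

The second is the heart of the paper. Put
\[
  t:=\lceil2000/\eps\rceil\,\ell\qquad\text{and}\qquad L:=84\ell+12t-11.
\]
Then $L=O(g)$, with a constant depending only on $\gamma$.

\begin{lemma}[Absorbing with paths]\label{lem:link}
  Let $N\ge n/(2L)$ be a multiple of $6a$. Let $U$ be a set of $N(L-1)$ vertices,
  all but at most $\eps|U|/4$ of which lie in atoms contained in $U$. Then for any
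  distinct vertices $x_1,\dots,x_N,y_1,\dots,y_N\notin U$ there are
  $x_iy_i$-paths of length $L$, for $i\in[N]$, whose interiors partition $U$.
\end{lemma}

\subsection{Placing the neighbours of leaves}

We cover $P$ in phases, using longer connections as the uncovered part shrinks.
This follows the approach of Montgomery~\cite{Mon} to covering a prescribed set
with a tree.

\begin{proof}[Proof of Lemma~\ref{lem:leaves}]
  Let $d:=\Delta^{10}$ and let $k_0$ be least with $d^{k_0}\ge m$. Root $S-\cL$
  arbitrarily and mark the neighbours of $\cL$. There are at least
  $\Delta^{21}|P|$ marked vertices. For $0\le k\le k_0$ put
  \[
    q_k:=|P|d^{1-k}\qquad\text{and}\qquad w_k:=5q_k\Delta^{4k+5}.
  \]
  As $|P|\ge m$, we have $q_k\ge m/d^{k-1}>1$. Moreover,
  $\sum_k2\Delta w_k\le11\Delta^{16}|P|<\Delta^{21}|P|$. By
  Lemma~\ref{lem:split}(i) we can thus cut off branches $S_{k_0},\dots,S_0$, in
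  this order, so that $S_k$ has at least $w_k$ marked vertices. Let $S_{-1}$ be
  what remains.

  A ball of radius $4k+4$ has at most $\Delta^{4k+5}$ vertices. So we can
  greedily choose at least $3q_k$ marked vertices of $S_k$ at distance more than
  $4k+4$ from each other and from the top of $S_k$. The \emph{slot} of a chosen
  vertex $z$ is the path from $z$ up to its ancestor at distance $2k+2$. The
  slots are pairwise disjoint.

  Embed $S_{-1},S_0,\dots,S_{k_0}$ in this order, each from the top downwards, by
  requests in the $2d$-system of $Q$. The image of the root is requested by an
  arbitrary vertex outside $Q$. There is one exception. Right after the top
  vertex of a slot in $S_k$ has been embedded, we make an \emph{attempt}. We look
  for a path $x_0\dots x_kwy_k\dots y_0$ such that
  \begin{itemize}
    \item $x_0$ is the image of this top vertex and $y_0\in P$ is uncovered;
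    \item $w\in Q'$ and the other interior vertices lie in $Q$, and all of them
      are unused;
    \item giving $x_i$ to $x_{i-1}$ and $y_i$ to $y_{i-1}$, for $i\in[k]$, keeps
      the assignment safe.
  \end{itemize}
  If there is such a path, we embed the slot along it. Otherwise the attempt
  \emph{fails} and we continue with ordinary requests. At all times, at most
  $|Q|/10$ vertices of $Q$ and $|P|$ vertices of $Q'$ are used, and every vertex
  owns at most $\Delta+1\le d$ vertices.

  We show by induction on $k$ that, once $S_k$ is embedded, fewer than $m/d^k$
  vertices of $P$ are uncovered. At most $q_k$ were uncovered before $S_k$, so
  at least $2q_k\ge\lceil m/d^k\rceil$ attempts in $S_k$ failed. Suppose that at
  least $m/d^k$ vertices are still uncovered. Then Lemma~\ref{lem:fans}, applied
  to the current assignment, gives a path from the starting vertex of a failed
  attempt to an uncovered vertex of $P$. Apart from its first vertex, this path
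  was also unused at the time of that attempt. The assignment at that time is a
  restriction of the current one, so by Lemma~\ref{lem:safe}(i) adding the path
  would have kept it safe. Hence the attempt did not fail, a contradiction.

  For $k=k_0$ we conclude that $P$ is covered, necessarily by marked vertices.
  For each of them put one adjacent leaf from $\cL$ into $\cL'$, and embed
  $\cL\setminus\cL'$ by requests.
\end{proof}

\subsection{Realising every permutation}

Before proving Lemma~\ref{lem:link} we give an outline. The Connecting Lemma
joins the pairs but leaves most of its pool unused. Lemma~\ref{lem:matching}
lets us sweep up these vertices with a chain of perfect matchings, but then we
lose control over which path ends where. If only a sixth of the paths go through
the matchings, we obtain a network that realises any given permutation except on
a given sixth of its inputs. We contract each network to the permutation it
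realises, which leaves a problem about $\Sym_N$.

Let $N$ be a multiple of $6$ and fix a partition $[N]=I_1\cup\dots\cup I_6$ into
equal parts. Let $H_i\le\Sym_N$ consist of the permutations that fix every point
outside $I_i$. The coset $\sigma H_i$ records the restriction of $\sigma$ to
$[N]\setminus I_i$.

\begin{definition}
  A random permutation $\sigma\in\Sym_N$ is \emph{balanced} if, for every
  $i\in[6]$, the coset $\sigma H_i$ is uniformly distributed.
\end{definition}

Six networks produce a balanced permutation, whatever happens to the paths we do
not control.

\begin{lemma}\label{lem:balanced}
  For $i\in[6]$, $\pi\in\Sym_N$, and $P\subseteq[N]$ of size $N/6$, let
  $F_i(\pi,P)\in\Sym_N$ agree with $\pi$ outside $P$. Let $\pi_1,\dots,\pi_6$ be
  independent and uniform in $\Sym_N$, and define
  \[
    \alpha_0:=\mathrm{id},\qquad
    \alpha_i:=F_i\big(\pi_i,\alpha_{i-1}(I_i)\big)\,\alpha_{i-1}.
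  \]
  Then $\alpha_6$ is balanced.
\end{lemma}
\begin{proof}
  Outside $I_i$, the permutation $\alpha_i$ agrees with $\pi_i\alpha_{i-1}$. So
  $\alpha_iH_i$ is uniform, whatever the law of $\alpha_{i-1}$ is. It remains to
  show that, for $j\ne i$, if $\alpha_{i-1}H_j$ is uniform then so is
  $\alpha_iH_j$.

  The coset $\alpha_{i-1}H_j$ determines the set $\alpha_{i-1}(I_i)$. Hence
  $\alpha_iH_j$ is a function of $\alpha_{i-1}H_j$ and $\pi_i$, and to compute its
  law we may assume that $\alpha_{i-1}$ is uniform on $\Sym_N$. Let $h\in H_i$.
  Replacing $\alpha_{i-1}$ by $\alpha_{i-1}h$ changes neither its law nor the set
  $\alpha_{i-1}(I_i)$, and it replaces $\alpha_i$ by $\alpha_ih$. So the law of
  $\alpha_i$ is constant on the cosets of $H_i$. As $\alpha_iH_i$ is uniform,
  $\alpha_i$ is uniform on $\Sym_N$, and in particular $\alpha_iH_j$ is uniform.
\end{proof}

Next we show that only parity can stop a product of twelve balanced permutations
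from taking every value. The proof is Fourier analytic, in the spirit
of~\cite{Dia,Gow}. We recall a similar passage from partial permutations to the
whole deck in recent work on the mixing time of the Thorp shuffle, and claim no
novelty for the estimate~\eqref{eq:norm}.

\begin{lemma}\label{lem:mix}
  Let $N$ be sufficiently large, let $\sigma_1,\dots,\sigma_{12}$ be independent
  balanced permutations, and let $\tau_0,\tau_1\in\Sym_N$ have opposite signs.
  Then there is a $\tau\in\{\tau_0,\tau_1\}$ such that
  $\Pr[\sigma_{12}\cdots\sigma_2\,\tau\,\sigma_1=\mathrm{id}]>0$.
\end{lemma}
\begin{proof}
  Let $\rho$ be an irreducible unitary representation of $\Sym_N$ of dimension
  $D$, and let $\sigma$ be balanced. We first bound the operator norm of
  $\E\rho(\sigma)$ by
  \begin{equation}\label{eq:norm}
    \|\E\rho(\sigma)\|\le\sqrt{18}\,D^{-1/4}.
  \end{equation}
  The restriction of $\rho$ to $H_1\times\dots\times H_6$ is an orthogonal sum of
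  irreducible representations $\rho_1\otimes\dots\otimes\rho_6$. Each summand has
  dimension at most $D$, so it has $\dim\rho_i\le D^{1/6}$ for some $i$. Group
  the summands by such an index. A unit vector $v$ then splits as an orthogonal
  sum $v_1+\dots+v_6$, where the span $W_i$ of $\rho(H_i)v_i$ involves only
  irreducible representations of $H_i$ of dimension at most $D^{1/6}$. As $W_i$
  is a quotient of the regular representation of $H_i$, it contains each
  irreducible $\psi$ at most $\dim\psi$ times. Theorem~\ref{thm:zeta} for
  $H_i\cong\Sym_{N/6}$ gives
  \[
    \dim W_i\le\sum_{\dim\psi\le D^{1/6}}(\dim\psi)^2
    \le D^{1/2}\sum_\psi(\dim\psi)^{-1}\le3D^{1/2}.
  \]
  Let $\Pi_i$ be the orthogonal projection onto $\rho(\sigma)W_i$. It depends only
  on the coset $\sigma H_i$, so its expectation is the same as for a uniform
  $\sigma$. By Schur's lemma, this expectation is $(\dim W_i)/D$ times the
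  identity. Hence, for every unit vector $w$,
  \[
    |\langle\E\rho(\sigma)v_i,w\rangle|\le\|v_i\|\,\E\|\Pi_iw\|
    \le\|v_i\|\Big(\frac{\dim W_i}{D}\Big)^{1/2}\le\sqrt3\,D^{-1/4}\|v_i\|.
  \]
  Since $\sum_i\|v_i\|\le\sqrt6$, this proves~\eqref{eq:norm}.

  Choose $\tau$ so that $\xi:=\sigma_{12}\cdots\sigma_2\tau\sigma_1$ satisfies
  $\E\sgn(\xi)\ge0$. By independence and~\eqref{eq:norm},
  $\|\E\rho(\xi)\|\le18^6(\dim\rho)^{-3}$. Fourier inversion and
  Theorem~\ref{thm:zeta} now give
  \[
    N!\,\Pr[\xi=\mathrm{id}]=\sum_\rho\dim\rho\cdot\tr\E\rho(\xi)
    \ge1+\E\sgn(\xi)-18^6\sum_{\dim\rho>1}(\dim\rho)^{-1}\ge1-o(1).\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
  By~\eqref{eq:ag} we have $N/(6a)\ge2/\eps$. Also $N\ell=\Omega(n)$, so a pool
  of size $48N\ell$ satisfies the hypothesis of Lemma~\ref{lem:connect} for up to
  $6N/5$ pairs. Reserve the following disjoint pools inside $U$:
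  \begin{itemize}
    \item $70$ pools of size $N$, to serve as terminals;
    \item one pool of size $48N\ell$ and two of size $N$, for a parity switch;
    \item for each $j\in[72]$, a pool $Q_j$ of size $48N\ell$ and pools
      $R_{j,1},\dots,R_{j,t}$, where $R_{j,1}$ and $R_{j,t}$ have size $N/6$ and
      the others have size between $(1-\eps)N/6$ and $(1-\eps/2)N/6$.
  \end{itemize}
  Their total size is at most
  $(1-\eps/2)12tN+4000N\ell\le(1-\eps/4)12tN\le(1-\eps/4)|U|$, so there are
  enough atoms.

  \emph{The switch.} By Lemma~\ref{lem:matching}, the two pools of size $N$
  reserved for the switch have a perfect matching. Keep $N-\ell$ of its edges.
  By Lemma~\ref{lem:connect}, join the ends of one further edge by two paths of
  length $\ell$ through the third pool. The resulting $2\ell$-cycle and the
  $N-\ell$ edges form a bipartite graph whose parts $J,J'$ have size $N$. It has
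  two perfect matchings, which differ by a cyclic permutation of length $\ell$.
  As $\ell$ is even, they have opposite signs.

  \emph{The networks.} We set up $72$ networks, each with $N$ inputs and $N$
  outputs. The inputs of the first are $x_1,\dots,x_N$ and the outputs of the
  last are $y_1,\dots,y_N$. The outputs of the sixth are $J$ and the inputs of the
  seventh are $J'$. In all other cases the outputs of a network are the inputs of
  the next one, and they form one of the $70$ terminal pools. Identify each of
  these sets with $[N]$, so that $x_i$ and $y_i$ correspond to $i$. The two
  matchings of the switch become permutations $\tau_0,\tau_1$ of opposite signs.

  The terminal pools, $J$, and $J'$ take up $72N$ vertices of $U$. This leaves
  $N(L-1)-72N=72u$ vertices, where
  \[
    u:=\frac{7N}{6}(\ell-1)+\frac{tN}{6}.
  \]
  The pools with index $j$ have at most $48N\ell+N/3+(1-\eps/2)tN/6\le u$
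  vertices in total. So we can partition the $72u$ vertices into sets
  $U_1,\dots,U_{72}$ of size $u$, where $U_j$ contains the pools with index $j$.

  \begin{claim}\label{cl:network}
    For every $j\in[72]$, $\pi\in\Sym_N$, and $P\subseteq[N]$ of size $N/6$,
    there are $N$ disjoint paths from the inputs to the outputs of the $j$th
    network whose interiors partition $U_j$. For $i\notin P$, the path from $i$
    has length $\ell$ and ends in $\pi(i)$. For $i\in P$, it has length
    $2\ell+t-1$.
  \end{claim}
  \begin{proof}
    Use Lemma~\ref{lem:connect} with $Q_j$ to join each input $i\notin P$ to the
    output $\pi(i)$, the inputs in $P$ bijectively to $R_{j,1}$, and $R_{j,t}$
    bijectively to the outputs in $\pi(P)$. The interiors of these $7N/6$ paths
    miss exactly $tN/6$ vertices of $U_j$. Partition those into sets
    $V_1,\dots,V_t$ of size $N/6$ with $R_{j,i}\subseteq V_i$. All these sets are
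    full, so Lemma~\ref{lem:matching} gives perfect matchings between consecutive
    ones. The matchings form $N/6$ disjoint paths of length $t-1$ from
    $V_1=R_{j,1}$ to $V_t=R_{j,t}$, which complete the construction.
  \end{proof}

  Fix one such system of paths for each $j,\pi,P$, and let $F_j(\pi,P)$ be the
  permutation it induces. It agrees with $\pi$ outside $P$. Group the networks
  into $12$ rounds of six consecutive ones. In each round choose the systems at
  random as in Lemma~\ref{lem:balanced}, independently of the other rounds. The
  rounds then induce independent balanced permutations
  $\sigma_1,\dots,\sigma_{12}$. A path that enters a round in $I_i$ is long in
  the $i$th network of that round and short in the other five. So every path
  crosses the round in exactly $7\ell+t-1$ steps.

  For every outcome and either setting $\tau$ of the switch, we therefore obtain
  $N$ disjoint paths of length $12(7\ell+t-1)+1=L$ whose interiors partition $U$.
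  They induce the permutation $\sigma_{12}\cdots\sigma_2\tau\sigma_1$. By
  Lemma~\ref{lem:mix}, for some outcome and some setting this is the identity,
  and then the $i$th path joins $x_i$ to $y_i$.
\end{proof}

\section{Assembling the pieces: Proofs of Theorems~\ref{thm:main}
  and~\ref{thm:cycles}}\label{sec:proof}

If the tree has many leaves, we (i) place the neighbours of some leaves on a
pool, (ii) embed everything except these leaves, and (iii) finish with a
matching. Otherwise the tree consists almost entirely of long bare paths, and we
embed the small remainder and apply Lemma~\ref{lem:link}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:cycles}]
  We first work with the fixed graph $G$ from~\eqref{eq:mindeg}. Put
  \[
    N_0:=10b\lceil1/\eps\rceil\qquad\text{and}\qquad
    \Lambda:=2000\Delta^{23}N_0/\eps.
  \]
  Both are constant multiples of $a$, with constants independent of $C$.

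  \paragraph{Many leaves.} Let $T$ be an $n$-vertex tree with at least $\Lambda$
  leaves. By Lemma~\ref{lem:split}(ii), split $T$ into subtrees with between
  $\lfloor\eps n/(1500\Delta)\rfloor$ and $\eps n/500$ vertices. There are at
  most $2000\Delta/\eps$ of them, so one of them, say $S$, contains a set $\cL$
  of at least $\Delta^{22}N_0$ leaves of $T$. Choose disjoint pools $P,R,Q,Q'$
  with
  \[
    |P|=N_0,\qquad|R|=N_0-10b,\qquad\eps n/40\le|Q|\le\eps n/20,\qquad
    |Q'|=\lceil2/\gamma\rceil N_0.
  \]
  Lemma~\ref{lem:leaves} gives a set $\cL'\subseteq\cL$ of $N_0$ leaves and an
  embedding of $S-\cL'$ into $P\cup Q\cup Q'$ that maps their neighbours onto
  $P$.

  Let $U$ be the set of unused vertices outside $R$, and let $F:=T-V(S)$. Then
  $v(F)=|U|-10b$. At most $|Q|+|Q'|+\log n\le\eps|U|$ vertices of $U$ lie outside
  the atoms contained in $U$, so $U$ is full. Each component of $F$ has more than
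  $b$ vertices and is joined to $S-\cL'$ by a single edge. Hence
  Lemma~\ref{lem:fill} extends the embedding to $T-\cL'$.

  The unused vertices now consist of $R$ and $10b\le\eps N_0$ others. They form a
  full set of size $N_0$, and Lemma~\ref{lem:matching} matches it to $P$. This
  embeds $\cL'$ and completes a copy of $T$.

  \paragraph{Few leaves, or long cycles.} Let $T$ be either an $n$-vertex tree
  with fewer than $\Lambda$ leaves, or a $2$-regular $n$-vertex graph whose
  cycles have length at least $1000L/\eps$. Take a largest family of
  vertex-disjoint bare paths of length $L$ in $T$. We claim that it misses at
  most $\eps n/500$ vertices. A tree as above has fewer than $2\Lambda$ vertices
  of degree other than two, and its other vertices form fewer than $2\Lambda$
  paths. So the family misses at most $2\Lambda(L+1)$ vertices, which is $O(n/C)$
  by~\eqref{eq:ag}. In the second case it misses at most $L$ vertices of each
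  cycle, and there are at most $\eps n/(1000L)$ cycles.

  Discard fewer than $6a$ paths so that their number $N$ becomes a multiple of
  $6a$, keeping at least one path in every cycle. By~\eqref{eq:ag} we have
  $N\ge n/(2L)$, so this is possible. Deleting the interiors of the $N$ paths
  leaves a forest $F$ with
  \[
    v(F)\le\eps n/500+6a(L+1)+2N\le\eps n/200.
  \]
  Extend $F$ to a tree on the same vertex set, still of maximum degree at most
  $\Delta$, by joining vertices of degree at most one in different components.
  Take a pool $Q$ with $\eps n/20\le|Q|\le\eps n/10$ and embed this tree by
  requests in the $\Delta$-system of $Q$, the root being requested by a vertex
  outside $Q$.

  The set $U$ of unused vertices has size $N(L-1)$. At most
  $|Q|+\log n\le\eps|U|/4$ of its vertices lie outside the atoms contained in
  $U$. Lemma~\ref{lem:link}, applied to the images of the ends of the $N$ paths,
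  completes a copy of $T$.

  \paragraph{All densities.} Since $L=O(g)$, the two cases and
  Lemma~\ref{lem:edges} prove both theorems for $p=C\log n/n$, with $2\gamma$ in
  place of $\gamma$. Now let $p'\ge p$, and suppose that
  $\Gamma'\sim G(n,p')$ has a spanning subgraph $G'$ with
  $\delta(G')\ge(1/2+3\gamma)np'$ that misses one of the required graphs. Fix
  such a $G'$ and keep each edge of $\Gamma'$ independently with probability
  $p/p'$, obtaining $\Gamma\sim\Gnp$. As $C$ is large, Chernoff's inequality and
  the union bound show that w.h.p.\ $G'\cap\Gamma$ satisfies~\eqref{eq:mindeg}.
  It still misses the same graph, so in that case $\Gamma$ violates
  Lemma~\ref{lem:edges}. Hence such a $G'$ exists with probability $o(1)$. As
  $\gamma$ can be taken arbitrarily small, both theorems follow.
\end{proof}

\end{document}
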